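\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Leb}{\operatorname{vol}}
\newcommand{\G}{\operatorname{G}}
\newcommand{\tr}{\operatorname{tr}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\TT{{\mathbb T}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\vep{\varepsilon}

\title[Converse of the entropy criterion]{Converse of the entropy criterion and realization of ergodic systems by $C^1$ diffeomorphisms}
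\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if an ergodic measure of a $C^1$ Anosov diffeomorphism of a torus satisfies the Pesin entropy formula in both time directions, then an arbitrarily $C^1$ small perturbation of the diffeomorphism makes this measure absolutely continuous. If the formula holds up to a small error, then a perturbation of comparable size suffices.

As an application, we solve the $C^1$ realization problem for absolutely continuous measures of positive entropy: every ergodic system with finite positive entropy is isomorphic to a $C^1$ Anosov diffeomorphism of the two-torus with an absolutely continuous invariant measure. This measure is physical, and its density can be taken arbitrarily close to $1$ in $L^1$. Without the Anosov property, absolutely continuous $C^1$ models exist on every closed manifold of dimension at least two.
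\end{abstract}

\maketitle

\section{Introduction}

\emph{Physical measures} go back to the work of Sinai, Ruelle and Bowen on hyperbolic attractors, see~\cite{Bow}. An invariant probability $\mu$ of a diffeomorphism $f$ is physical if its \emph{basin}
$$
\Big\{x:\ \frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}\to\mu\Big\}
$$
has positive volume. By Birkhoff's theorem, every ergodic measure which is absolutely continuous with respect to the volume is physical.

For a $C^1$ partially hyperbolic diffeomorphism $f$, Hua, Yang and Yang~\cite{HYY} and Crovisier, Yang and Zhang~\cite{CYZ} proved the following \emph{entropy criterion}: for almost every point, all limits of the empirical measures lie in the set $\G^u(f)$ of measures that satisfy the Pesin formula along the unstable foliation. When $f$ is Anosov,
$$
\G^u(f)=\Big\{\mu:\ h_\mu(f)=\int\log\big|\det Df|_{E^u}\big|\,d\mu\Big\}.
$$
So physical measures belong to $\G^u(f)$, and absolutely continuous ergodic measures belong to $\G^u(f)\cap\G^u(f^{-1})$. More generally, for an invariant measure $\mu$ on a hyperbolic set we define the \emph{defect}
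$$
\Delta(f,\mu)=\int\Big(\log\big|\det Df|_{E^u}\big|-\log\big|\det Df|_{E^s}\big|\Big)d\mu-2h_\mu(f).
$$
Ruelle's inequality~\cite{R78} for $f$ and $f^{-1}$ shows that $\Delta(f,\mu)\ge0$, with equality exactly when the Pesin formula holds in both time directions. Absolute continuity implies $\Delta(f,\mu)=0$, see Sun and Tian~\cite{ST}.

With more regularity the entropy formula is very restrictive. A transitive $C^{1+\alpha}$ Anosov diffeomorphism has only one measure in $\G^u(f)$; it is absolutely continuous along unstable leaves and it is Bernoulli~\cite{Bow}. Ding, Gan and Tong~\cite{DGT} recently proved that the formula still forces absolute continuity along the leaves when the derivative is Dini continuous, and that this fails in class $C^1$. Much of our knowledge of the $C^1$ case comes from generic results (\cite{CQ,Q}) and from particular examples, such as those of Bowen~\cite{Bow2}, Robinson and Young~\cite{RY}, Quas~\cite{Quas} and Kosloff~\cite{Kos}. It is natural to ask whether the entropy criterion is the only restriction on the measures that can be seen by the volume. There are three difficulties:
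\begin{itemize}
\item a general ergodic measure has no Gibbs property, no mixing, and no rate in the Shannon--McMillan--Breiman theorem;
\item it has no local product structure, so one cannot treat the stable and unstable directions separately, as is done for Bowen's horseshoe;
\item a perturbation of the map at one scale moves the measure at all smaller scales.
\end{itemize}

Recall that if $\Lambda$ is a hyperbolic set of $f$ and $g$ is $C^1$ close to $f$, then there is an embedding $z_g$ of $\Lambda$, close to the inclusion, with $g\circ z_g=z_g\circ f$. The \emph{continuation} of an invariant measure $\mu$ on $\Lambda$ is $\mu_g=(z_g)_*\mu$. The systems $(g,\mu_g)$ and $(f,\mu)$ are isomorphic. Our first theorem is a converse of the entropy criterion.

\begin{main}\label{main.converse}
Let $\Lambda$ be a hyperbolic set of a $C^1$ diffeomorphism $f$ of $\TT^d$; for instance, $f$ is Anosov and $\Lambda=\TT^d$. There are $C_*,\delta_*>0$ with the following property. For every ergodic measure $\mu$ on $\Lambda$ and every $\delta$ with $\Delta(f,\mu)<\delta\le\delta_*$, there is a $C^1$ diffeomorphism $g$ with $d_{C^1}(f,g)\le C_*\delta$ such that $\mu_g$ is absolutely continuous, and hence physical.

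In particular, $\Delta(f,\mu)=0$ if and only if $f$ is a $C^1$ limit of diffeomorphisms $g$ for which $\mu_g$ is absolutely continuous.
\end{main}

\begin{remark}
The constants do not depend on $\mu$. Theorem~\ref{main.converse} may be compared with the theorem of Israel and Phelps~\cite{IP} that every ergodic measure of a shift is an equilibrium state of some continuous potential. That result concerns the entropy formula itself, while here the formula is the hypothesis and absolute continuity is the conclusion.
\end{remark}

The main application is to the \emph{realization problem}, which goes back to von Neumann: which ergodic systems are isomorphic to a diffeomorphism of a compact manifold with a smooth, or at least absolutely continuous, invariant measure? Here an ergodic system is an invertible ergodic transformation of a standard probability space. By Kushnirenko~\cite{Kus}, the entropy must be finite. Lind and Thouvenot~\cite{LT} showed that this is sufficient if one allows homeomorphisms, or if one allows singular measures. For diffeomorphisms with absolutely continuous measures, the known constructions realize special classes of systems, see for example~\cite{AK,Kat}. In higher regularity there are further obstructions. For a $C^2$ surface diffeomorphism, an absolutely continuous ergodic measure of positive entropy is Bernoulli up to a finite period~\cite{Pes,L84}. Also, a recent preprint~\cite{OAI} gives a zero entropy system with no $C^\infty$ volume preserving model in any dimension.

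In class $C^1$ and for positive entropy, there is no obstruction besides Kushnirenko's.

\begin{main}\label{main.realization}
Let $(X,m,T)$ be an ergodic system with $0<h_m(T)<\infty$, and let $d\ge2$.
\begin{itemize}
\item[(i)] For every $\vep>0$, there is a $C^1$ Anosov diffeomorphism $g$ of $\TT^d$ with an invariant probability $\varrho\cdot\Leb$, where $\int|\varrho-1|\,d\Leb<\vep$, such that $(\TT^d,\varrho\cdot\Leb,g)$ is isomorphic to $(X,m,T)$.
\item[(ii)] Every closed manifold of dimension $d$ has a $C^1$ diffeomorphism with an absolutely continuous invariant probability, such that the resulting system is isomorphic to $(X,m,T)$.
\end{itemize}
\end{main}

\begin{remark}
An absolutely continuous invariant measure of a $C^1$ Anosov diffeomorphism has finite positive entropy, by the entropy formula. So (i) gives the complete list of ergodic systems that occur in this way. The measure in (i) is physical, and its basin has volume larger than $1-\vep$.
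\end{remark}

The models in (i) are found next to classical systems:

\begin{main}\label{main.local}
Let $f$ be a $C^2$ volume preserving Anosov diffeomorphism of $\TT^d$ with $h_{\Leb}(f)<h_{top}(f)$, and let $(X,m,T)$ be any ergodic system with $h_m(T)=h_{\Leb}(f)$. Then the diffeomorphism $g$ in Theorem~\ref{main.realization}(i) can be taken arbitrarily $C^1$ close to $f$.
\end{main}

Apply Theorem~\ref{main.realization} to Ornstein's $K$-automorphism which is not Bernoulli~\cite{Orn}, and to products of a Bernoulli shift with a zero entropy system. This gives:

\begin{maincor}\label{maincor.examples}
There is a $C^1$ Anosov diffeomorphism of $\TT^2$ with an absolutely continuous physical measure which has the $K$-property but is not Bernoulli. Moreover, every ergodic system of zero entropy is the Pinsker factor of an absolutely continuous physical measure of some $C^1$ Anosov diffeomorphism of $\TT^2$.
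\end{maincor}

Two questions are not settled here. We do not obtain $\varrho\equiv1$, nor $\varrho>0$ almost everywhere. And systems of zero entropy are realized only as factors.

The proof of Theorem~\ref{main.converse} goes through the dyadic scales one at a time. At each scale we measure how far the current measure is from being uniform, and we perturb the map proportionally to this deviation. The key observation is that the defect then drops by a multiple of the squared deviation. Since the defect cannot be negative, the deviations are square summable, and this yields absolute continuity. The last implication is in the spirit of Kakutani~\cite{Kak} and of Fefferman, Kenig and Pipher~\cite{FKP}.

The rest of the paper is arranged as follows. Section~\ref{s.preliminary} collects facts on hyperbolic cocycles and dyadic grids. The perturbations are defined in Section~\ref{s.construction}, the decay of the defect is proved in Section~\ref{s.energy}, and absolute continuity in Section~\ref{s.ac}. Section~\ref{s.proofA} completes the proof of Theorem~\ref{main.converse}. Theorems~\ref{main.realization} and~\ref{main.local} are proved in Section~\ref{s.realization}.

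\section{Preliminary}\label{s.preliminary}

Until the end of Section~\ref{s.proofA}, we fix $f$ and $\Lambda$ as in Theorem~\ref{main.converse}, and an ergodic measure $\mu$ on $\Lambda$. The letter $C$ denotes constants which depend only on $f$ and $\Lambda$, and $\|\cdot\|_p$ is the norm of $L^p(\mu)$. Tangent spaces are identified with $\RR^d$. We use the maximum norm on $\RR^d$, and $B(x,s)$ is the closed ball for the induced distance on $\TT^d$. The distance $d_{C^1}$ is the larger of the uniform distances between the maps and between their derivatives.

\subsection{Hyperbolic cocycles}
For a small $r>0$, let $\cA$ be the set of measurable maps $A:\Lambda\to GL(d,\RR)$ with $|A-Df|\le r$ everywhere. By the cone criterion, each $A\in\cA$ is a hyperbolic cocycle over $f$, with constants independent of $A$. Denote its splitting by $E^u_A\oplus E^s_A$ and the two projections by $\pi^u_A,\pi^s_A$. We put $S_A=\pi^u_A-\pi^s_A$, so that $S_A^2=I$.

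For $\omega\in\Lambda$, the operator $(v_t)\mapsto(v_t-A(f^{t-1}\omega)v_{t-1})$ is invertible on bounded sequences. The kernel of its inverse satisfies $|G(t,s)|\le C\theta^{|t-s|}$ for a uniform $\theta\in(0,1)$, and $G(0,0)=\pi^s_A(\omega)$. Hence any bounded solution of $v\circ f=Av+e$ satisfies
\begin{equation}\label{eq.green}
|v(\omega)|\le C\sum_{t\in\ZZ}\theta^{|t|}|e(f^t\omega)|.
\end{equation}
The resolvent identity for two such operators shows that, for all $A,A'\in\cA$ and all $\omega,\omega'\in\Lambda$,
\begin{equation}\label{eq.splitting}
|S_A(\omega)-S_{A'}(\omega')|\le C\sum_{t\in\ZZ}\theta^{|t|}|A(f^t\omega)-A'(f^t\omega')|.
\end{equation}

Write $\lambda^*(A)=\int\log\big|\det A|_{E^*_A}\big|\,d\mu$ for $*=u,s$, and $\cL(A)=\lambda^u(A)-\lambda^s(A)$. The derivative of $\cL$ is well known (Ruelle~\cite{R79}). We need an $L^2$ bound on the remainder.

\begin{lemma}\label{l.taylor}
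If $A$ and $A+H$ belong to $\cA$, then
$$
\Big|\cL(A+H)-\cL(A)-\int\tr(S_AA^{-1}H)\,d\mu\Big|\le C\|H\|_2^2.
$$
\end{lemma}

\begin{proof}
Since $r$ is small, $E^u_{A+H}$ is the graph of a linear map $P:E^u_A\to E^s_A$ with $|P|\le C|S_{A+H}-S_A|$. By~\eqref{eq.splitting} and the invariance of $\mu$, $\|P\|_2\le C\|H\|_2$. Identify $E^u_{A+H}$ with $E^u_A$ by means of $\pi^u_A$. This changes the logarithm of the Jacobian by a bounded coboundary, and $A+H$ becomes $A\big(I+\pi^u_AA^{-1}H(I+P)\big)$. Therefore
$$
\lambda^u(A+H)-\lambda^u(A)=\int\Big(\tr(\pi^u_AA^{-1}H)+O\big(|H||P|+|H|^2\big)\Big)d\mu.
$$
The same holds for $\lambda^s$, and we subtract the two formulas.
\end{proof}

\subsection{Continuation of measures}
Take a continuous field of unstable cones $\cC(\omega)$, $\omega\in\Lambda$. For small $r$, every matrix within $r$ of $Df(\omega)$ maps $\cC(\omega)$ into $\cC(f\omega)$, and $\cC(\omega)$ is uniformly transverse to $E^s_A(\omega)$ for all $A\in\cA$. Fix a small $r_1>0$ such that, whenever $|\omega-\omega'|\le3r_1$, the cone $\cC(\omega)$ contains $E^u_{Df}(\omega')$ and is uniformly transverse to $E^s_{Df}(\omega')$. We require the same for stable cones and inverse matrices.

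Next, fix $\delta_0\in(0,1)$ so small that every $g$ in $\cU=\{g:d_{C^1}(f,g)\le5\delta_0\}$ is a diffeomorphism which satisfies
$$
|z_g(\omega)-\omega|\le r_1,\qquad |Dg(x)-Df(\omega)|\le r\quad\text{for }\omega\in\Lambda,\ |x-\omega|\le2r_1,
$$
and such that $g$ and $g^{-1}$ have a Lipschitz constant $L_0$ independent of $g$. We also fix $\alpha\in(0,1)$ with $\theta L_0^\alpha<1$.

For $g\in\cU$ we have $A_g=Dg\circ z_g\in\cA$, and
\begin{equation}\label{eq.ruelle}
\Delta(g):=\Delta(g,\mu_g)=\cL(A_g)-2h_\mu(f)\ge0.
\end{equation}

\begin{lemma}\label{l.shadow}
For $g,g'\in\cU$,
$$
\sup|z_{g'}-z_g|\le C\sup|g'-g|\quad\text{and}\quad\|z_{g'}-z_g\|_2\le C\|(g'-g)\circ z_g\|_2.
$$
\end{lemma}

\begin{proof}
The small vector $v=z_{g'}-z_g$ satisfies $v\circ f=Av+(g'-g)\circ z_g$, where $A=\int_0^1Dg'(z_g+sv)\,ds\in\cA$. Apply~\eqref{eq.green} and the invariance of $\mu$.
\end{proof}

By Lemmas~\ref{l.taylor} and~\ref{l.shadow}, the function $\Delta$ is continuous on $\cU$.

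\subsection{Entropy formula for Lipschitz limits}
The next lemma is proved by Ma\~n\'e's argument~\cite{Man}. We give the details because the map is only Lipschitz.

\begin{lemma}\label{l.pesin}
Let $g_n\in\cU$, and suppose that $g_n\to g$ and $z_{g_n}\to z$ uniformly. Assume that $z_*\mu$ is absolutely continuous, and that $Dg\circ z$ agrees $\mu$-almost everywhere with some $A\in\cA$. Then $\cL(A)\le2h_\mu(f)$.
\end{lemma}

\begin{proof}
The map $g$ is a bi-Lipschitz homeomorphism and $g\circ z=z\circ f$. We prove that $\lambda^u(A)\le h_\mu(f)$. The inequality $-\lambda^s(A)\le h_\mu(f)$ follows by reversing time.

Let $\cP$ be a finite partition of $\TT^d$ with diameter less than $r_1$, and $\cP_t=\bigvee_{j=0}^tg^{-j}\cP$. Let $\eta>0$. By the theorems of Rademacher, Birkhoff, Shannon--McMillan--Breiman and Egorov, there is a compact set $\Omega\subset\Lambda$ with $\mu(\Omega)>0$ such that, for all large $t$:
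\begin{itemize}
\item $z(\Omega)$ meets at most $e^{t(h_\mu(f)+\eta)}$ atoms of $\cP_t$;
\item for $\omega\in\Omega$, the map $g^t$ is differentiable at $z(\omega)$, and its Jacobian along any subspace of $\cC(\omega)$ of dimension $u=\dim E^u$ is at least $e^{t(\lambda^u(A)-\eta)}$.
\end{itemize}
The set $z(\Omega)$ has positive volume. By Fubini's theorem, there are $\omega_0\in\Omega$ and a disk $\cD\subset B(z(\omega_0),r_1/2)$ parallel to $E^u_{Df}(\omega_0)$, such that $N=\cD\cap z(\Omega)$ has positive volume in $\cD$.

If $x=z(\omega)$ and $|y-x|\le r_1$, then $g(y)-g(x)=\bar A(y-x)$ for a matrix $\bar A$ within $r$ of $Df(\omega)$, namely a limit of averages of $Dg_n$. Hence, if $x=z(\omega)$ and $y$ belong to $N\cap P$ for an atom $P\in\cP_t$, then $g^t(y)-g^t(x)\in\cC(f^t\omega)$. All the points $f^t\omega$ that occur for a given $P$ are within $3r_1$ of each other. So $g^t(N\cap P)$ is a graph of bounded diameter and bounded Lipschitz constant, and its $u$-dimensional measure is at most $C$. The area formula gives $\Leb_\cD(N\cap P)\le Ce^{-t(\lambda^u(A)-\eta)}$. Summing over $P$ and letting $t\to\infty$, we get $\lambda^u(A)\le h_\mu(f)+2\eta$.
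\end{proof}

\subsection{Dyadic grids and a random walk}\label{ss.grids}
Let $\varphi$ be the convolution of four copies of the indicator function of $[-\frac12,\frac12]^d$. It is a $C^2$ probability density supported in $[-2,2]^d$, and its integer translates sum to $1$. For $n\ge10$ and $q$ in the grid $\Gamma_n=2^{-n}\ZZ^d/\ZZ^d$, put
$$
\varphi_{n,q}(x)=\varphi(2^n(x-q)),\qquad\psi_{n,q}=2^{nd}\varphi_{n,q},\qquad B_{n,q}=B(q,9\cdot2^{-n}).
$$
For each $n$, the balls $B_{n,q}$ have bounded overlap.

Let $\zeta_n$ be independent random vectors in $\{-2,\dots,2\}^d$, whose coordinates are independent sums of four fair signs $\pm\frac12$. The \emph{walk} starting from a point $q_{n_0}\in\Gamma_{n_0}$ is defined by
$$
q_{n+1}=q_n+2^{-n-1}\zeta_{n+1}\in\Gamma_{n+1}.
$$
It has the following properties.
\begin{itemize}
\item[(W1)] It converges to a point $q_\infty$, and $|q_j-q_n|\le2\cdot2^{-n}$ for $n\le j\le\infty$. Given the walk up to time $n$, the point $q_\infty$ has density $\psi_{n,q_n}$. This is because $\sum_{j\ge1}\pm2^{-j-1}$ is uniform on $[-\frac12,\frac12]$.
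\item[(W2)] For every finite measure $\nu$, the sequence $\nu(\psi_{n,q_n})$ is a martingale. Indeed, by (W1), $\psi_{n,q_n}$ is the conditional expectation of $\psi_{n+1,q_{n+1}}$.
\item[(W3)] If $q_{n_0}$ is uniform on $\Gamma_{n_0}$, then $q_n$ is uniform on $\Gamma_n$. This is because each coordinate of $\zeta_n$ is even with probability $\frac12$.
\end{itemize}

For $j\in\ZZ^d$ with $|j|\le14$, let $\chi_j(x)=2^d\varphi(2x-j)-\varphi(x)$. This function is $C^2$, has zero integral, and is supported in $[-8,8]^d$. Integrating in one variable at a time, we find a $C^2$ vector field $V_j$ supported in the same cube with
$$
\operatorname{div}V_j=\chi_j.
$$

\section{Construction of the perturbations}\label{s.construction}

All the main theorems follow from the next proposition. Its proof ends in Section~\ref{s.proofA}.

\begin{proposition}\label{p.main}
For every $\vep\in(0,\frac12]$ there is $c(\vep)\in(0,1)$, independent of $\mu$, with the following property. Let $0<\delta\le\delta_0$, let $f_0$ be a $C^2$ map with $d_{C^1}(f,f_0)\le\delta_0$, and let $n_0\ge10$ satisfy
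\begin{equation}\label{eq.start}
\Delta(f_0)+\big(2^{-\alpha n_0}\sup|D^2f_0|\big)^2\le c(\vep)\,\delta.
\end{equation}
Then there is a $C^1$ diffeomorphism $g$ with $d_{C^1}(f_0,g)\le4\delta$, equal to $f_0$ outside the $11\cdot2^{-n_0}$-neighborhood of $z_{f_0}(\Lambda)$, such that $\mu_g$ has a density $\varrho$.

If moreover $|\mu_{f_0}(\psi_{n_0,q})-1|\le\vep$ for all $q\in\Gamma_{n_0}$, then $\int|\varrho-1|\,d\Leb\le8\vep$.
\end{proposition}

Fix $\delta$, $f_0$ and $n_0$ as in the statement. Put
$$
\tau_k=2^{-k}\delta,\qquad\kappa_k=\gamma\tau_k,
$$
where $\gamma\in(0,1)$ is a small constant depending only on $f$ and $\Lambda$. The constants $C$ will not depend on $\gamma$.

A \emph{schedule} is a finite or infinite sequence of integers $n_0<n_1<\cdots$. It divides the integers $n\ge n_0$ into \emph{stages} $J_k=[n_k,n_{k+1})$. If the schedule is finite, then its last stage is unbounded. Given a schedule, we construct $C^2$ maps $g_n\in\cU$ by induction, starting from $g_{n_0}=f_0$. We write
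$$
z_n=z_{g_n},\quad A_n=A_{g_n},\quad S_n=S_{A_n},\quad\mu_n=\mu_{g_n},
$$
and for $q\in\Gamma_n$,
$$
m_n(q)=\mu_n(\varphi_{n,q}),\qquad\rho_n(q)=\mu_n(\psi_{n,q})=2^{nd}m_n(q).
$$
Thus $\rho_n$ is the density of $\mu_n$ at scale $2^{-n}$. Let
$$
K=5\cdot31^d,\qquad\bar\rho(x)=\sum_{p\in\Gamma_{n_0},\ |p-x|\le10\cdot2^{-n_0}}\rho_{n_0}(p).
$$

\begin{definition}\label{d.active}
For $n\in J_k$, a point $q\in\Gamma_n$ is \emph{active} if
\begin{itemize}
\item[(a)] $\mu_n(B_{n,q})\le Km_n(q)$;
\item[(b)] $\rho_n(q)\ge\bar\rho(q)/(2K)>0$;
\item[(c)] $|Dg_n(q)-Dg_{n_k}(q)|\le\tau_k$.
\end{itemize}
\end{definition}

For active $q\in\Gamma_n$ and $|j|\le14$, we define the \emph{deviations}
\begin{equation}\label{eq.deviation}
\xi_n(q,j)=\frac{\mu_n(\psi_{n+1,\,q+2^{-n-1}j})}{\rho_n(q)}-1=\frac1{m_n(q)}\int\chi_j(2^n(x-q))\,d\mu_n(x),
\end{equation}
and we put
$$
\xi_n(q)=\Big(\sum_j\xi_n(q,j)^2\Big)^{1/2},\qquad I_n=\sum_{q\text{ active}}m_n(q)\,\xi_n(q)^2.
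$$
Condition (a) gives $\xi_n(q)\le C$. Let $M_{n,q}$ be the $\mu$-average of the matrix $A_nS_n$ over $z_n^{-1}(B_{n,q})$. For $n\in J_k$, we set $g_{n+1}=g_n+Y_n$, where
\begin{equation}\label{eq.Y}
Y_n=\sum_{q\text{ active}}Y_{n,q},\qquad Y_{n,q}(x)=-\kappa_k2^{-n}\sum_j\xi_n(q,j)\,M_{n,q}V_j(2^n(x-q)).
\end{equation}
Note that $Y_{n,q}$ is supported in $B(q,8\cdot2^{-n})$, and that for $i=0,1,2$,
\begin{equation}\label{eq.size}
|D^iY_{n,q}|\le C\kappa_k\xi_n(q)2^{n(i-1)},\qquad|D^iY_n|\le C\kappa_k2^{n(i-1)}.
\end{equation}
In particular,
\begin{equation}\label{eq.second}
|D^2(g_n-g_{n_k})|\le C\kappa_k2^n\quad\text{for }n\in J_k.
\end{equation}

\begin{lemma}\label{l.uniform}
If $\gamma$ is small, then for every $n\in J_k$ we have
$$
\sup|Dg_{n+1}-Dg_{n_k}|\le2\tau_k,\qquad d_{C^1}(f_0,g_{n+1})\le4\delta,\qquad\sup|z_{n+1}-z_n|\le2^{-n-2}.
$$
In particular $g_{n+1}\in\cU$, and the induction continues.
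\end{lemma}

\begin{proof}
If $x$ lies in the support of some $Y_{n,q}$, then (c), \eqref{eq.size} and~\eqref{eq.second} give
$$
|Dg_{n+1}(x)-Dg_{n_k}(x)|\le\tau_k+C\kappa_k\le2\tau_k.
$$
At any other point the derivative does not change. This proves the first bound by induction. The second follows from $\sum_k2\tau_k=4\delta$ and $\sum_n\sup|Y_n|\le C\gamma\delta$. The third follows from Lemma~\ref{l.shadow} and~\eqref{eq.size}.
\end{proof}

So $g_n$ converges uniformly to a bi-Lipschitz homeomorphism $g_\infty$, and $z_n$ converges uniformly to a map $z_\infty$ with $g_\infty\circ z_\infty=z_\infty\circ f$. Moreover,
\begin{equation}\label{eq.drift}
|z_j-z_n|\le2^{-n-1}\quad\text{for }n\le j\le\infty.
\end{equation}
The measure $\mu_\infty=(z_\infty)_*\mu$ is invariant and ergodic for $g_\infty$.

\section{The decay of the defect}\label{s.energy}

In this section we bound $\sum_nI_n$ in terms of the defect. Define functions on $\Lambda$ by
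$$
a_n(\omega)=\kappa_k\sum_{q\text{ active},\ z_n(\omega)\in B_{n,q}}\xi_n(q)\qquad(n\in J_k),
$$
$$
b_n=2^{-\alpha n}\sup|D^2f_0|+\sum_{j=n_0}^{n-1}2^{-\alpha(n-j)}a_j.
$$
The first is the local size of the $n$th perturbation, and the second controls the nonlinearity of $g_n$ at scale $2^{-n}$. Both are bounded by $C$, in view of~\eqref{eq.start}. By bounded overlap and condition (a),
\begin{equation}\label{eq.a}
\|a_n\|_2^2\le C\kappa_k^2I_n.
\end{equation}
We consider the \emph{energy} $\cE_n=\Delta(g_n)+\|b_n\|_2^2$. It is non-negative by~\eqref{eq.ruelle}.

\begin{proposition}\label{p.energy}
If $\gamma$ is small, then $\cE_{n+1}\le\cE_n-\frac12\kappa_kI_n$ for every $n\in J_k$. Consequently,
\begin{equation}\label{eq.sumI}
\sum_{n\in J_k}I_n\le2\,\cE_{n_k}/\kappa_k.
\end{equation}
\end{proposition}

We first need to know that freezing the matrix $A_nS_n$ in~\eqref{eq.Y} causes a small error.

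\begin{lemma}\label{l.rough}
\begin{itemize}
\item[(i)] If $|x-z_n(\omega)|\le2^{-n}$, then $|D^2g_n(x)|\le C2^nb_n(\omega)$.
\item[(ii)] There is a function $\tilde b_n\ge0$ with $\|\tilde b_n\|_2\le C\|b_n\|_2$ such that, for all active $q\in\Gamma_n$,
$$
\int_{z_n^{-1}(B_{n,q})}|A_nS_n-M_{n,q}|\,d\mu\le C\int_{z_n^{-1}(B_{n,q})}\tilde b_n\,d\mu.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $|x-z_n(\omega)|\le2^{-n}$ and $j<n$. Then $|x-z_j(\omega)|\le2^{-j}$ by~\eqref{eq.drift}. So if $x$ is in the support of $Y_{j,q}$, then $z_j(\omega)\in B_{j,q}$, and $q$ contributes to $a_j(\omega)$. By~\eqref{eq.size} we get $|D^2Y_j(x)|\le C2^ja_j(\omega)$, and (i) follows by summing over $j$.

By~\eqref{eq.size} again, if $j\in J_l$ then $DY_{j,q}$ is $\alpha$-H\"older with constant $C\kappa_l\xi_j(q)2^{\alpha j}$. To compare $Dg_n$ at $z_n(\omega)$ and at $z_n(\omega')$, we only need $Df_0$ and the terms whose support contains one of these two points. Hence, for all $\omega,\omega'\in\Lambda$,
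\begin{equation}\label{eq.holder}
|A_n(\omega)-A_n(\omega')|\le C\big(b_n(\omega)+b_n(\omega')\big)\big(2^n|z_n(\omega)-z_n(\omega')|\big)^\alpha.
\end{equation}
Put $\tilde b_n=\sum_{t\in\ZZ}(\theta L_0^\alpha)^{|t|}\,b_n\circ f^t$. Then $\|\tilde b_n\|_2\le C\|b_n\|_2$, because $\mu$ is invariant and $\theta L_0^\alpha<1$. If $z_n(\omega)$ and $z_n(\omega')$ lie in $B_{n,q}$, then
$$
|z_n(f^t\omega)-z_n(f^t\omega')|\le18\cdot2^{-n}L_0^{|t|}.
$$
So~\eqref{eq.splitting} and~\eqref{eq.holder} give
$$
|A_nS_n(\omega)-A_nS_n(\omega')|\le C\big(\tilde b_n(\omega)+\tilde b_n(\omega')\big).
$$
Averaging over $\omega'$ and integrating over $\omega$ proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.energy}]
Let $v_n=z_{n+1}-z_n$. Since $|Y_n\circ z_n|\le C2^{-n}a_n$, Lemma~\ref{l.shadow} gives
\begin{equation}\label{eq.v}
\|v_n\|_2\le C2^{-n}\|a_n\|_2.
\end{equation}
Write $A_{n+1}-A_n=H+H'$, where
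$$
H=DY_n\circ z_n,\qquad H'=Dg_{n+1}\circ z_{n+1}-Dg_{n+1}\circ z_n.
$$
Then $|H|\le Ca_n$, and $|H'|\le C2^nb_{n+1}|v_n|$ by Lemma~\ref{l.rough}(i). Therefore
$$
\|H\|_2+\|H'\|_2\le C\|a_n\|_2,\qquad\|H'\|_1\le C\|b_{n+1}\|_2\|a_n\|_2.
$$

Now we compute the first order effect of $H$. Since $S_nA_n^{-1}$ is the inverse of $A_nS_n$,
$$
\tr\big(S_nA_n^{-1}M_{n,q}DV_j\big)=\operatorname{div}V_j+O\big(|A_nS_n-M_{n,q}|\,|DV_j|\big).
$$
Using $\operatorname{div}V_j=\chi_j$, \eqref{eq.deviation} and Lemma~\ref{l.rough}(ii), we obtain
\begin{align*}
\int\tr(S_nA_n^{-1}H)\,d\mu
&\le-\kappa_k\sum_{q,j}m_n(q)\,\xi_n(q,j)^2+C\kappa_k\sum_q\xi_n(q)\int_{z_n^{-1}(B_{n,q})}\tilde b_n\,d\mu\\
&=-\kappa_kI_n+C\int a_n\tilde b_n\,d\mu,
\end{align*}
where $q$ runs over the active points. Since $b_{n+1}=2^{-\alpha}(b_n+a_n)$, Lemma~\ref{l.taylor} yields
$$
\Delta(g_{n+1})-\Delta(g_n)\le-\kappa_kI_n+C\|a_n\|_2\big(\|a_n\|_2+\|b_n\|_2\big).
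$$
We also have
$$
\|b_{n+1}\|_2^2-\|b_n\|_2^2\le-(1-4^{-\alpha})\|b_n\|_2^2+2\|a_n\|_2\|b_n\|_2+\|a_n\|_2^2.
$$
Add these inequalities, and absorb the mixed terms into the negative multiple of $\|b_n\|_2^2$. By~\eqref{eq.a},
$$
\cE_{n+1}-\cE_n\le-\kappa_kI_n+C\|a_n\|_2^2\le-\kappa_k(1-C\kappa_k)I_n.
$$
As $\kappa_k\le\gamma$, this proves the proposition.
\end{proof}

\section{Absolute continuity of the limit}\label{s.ac}

In this section we show that small total deviation implies absolute continuity.

\begin{proposition}\label{p.ac}
For every $\vep\in(0,\frac12]$ there is $\sigma\in(0,1)$, depending only on $\vep$, $f$ and $\Lambda$, with the following property. If a schedule satisfies $\sum_{n\ge n_0}I_n\le\sigma$, then $\mu_\infty$ has a density $\varrho$. If moreover $|\rho_{n_0}-1|\le\vep$ on $\Gamma_{n_0}$, then $\int|\varrho-1|\,d\Leb\le8\vep$.
\end{proposition}

The idea is to follow the walk of Section~\ref{ss.grids}. Along it, both the density and the accumulated change of the derivative are close to martingales of small variance. So the walk has a good chance of remaining active forever, with almost constant density.

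Assume that $\sum_nI_n\le\sigma$, and start the walk with the distribution
$$
\PP(q_{n_0}=p)=m_{n_0}(p).
$$
The maps $g_n$ are not random; the walk serves only to study them. By (W1), the point $q_\infty$ has density $\sum_p\rho_{n_0}(p)\varphi_{n_0,p}$. We write $\rho_*=\rho_{n_0}(q_{n_0})$, which is almost surely positive.

\subsection{The change of the derivative}

\begin{lemma}\label{l.load}
The derivatives $Dg_n$ converge to $Dg_\infty$ in $L^2(\Leb)$. If $\gamma$ is small, then the probability that some $q_n$ violates condition (c) is at most $C\sigma$.
\end{lemma}

\begin{proof}
For each $n\in J_k$, let $Y_n'$ be the sum of $Y_{n,q}$ over any set of active points, and let $s_n^2=\kappa_k^2\sum2^{-nd}\xi_n(q)^2$, summed over the same set. By~\eqref{eq.size}, the norm of $D^iY'_n$ in $L^2(\Leb)$ is at most $C2^{n(i-1)}s_n$. Integration by parts shows that, for $j\le n$, the inner product of $DY_j'$ and $DY_n'$ is at most $C2^{j-n}s_js_n$ in absolute value. Hence, for any finite set of indices $n$,
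\begin{equation}\label{eq.bessel}
\int\Big|\sum_nDY_n'\Big|^2d\Leb\le C\sum_ns_n^2.
\end{equation}
The function $\bar\rho$ takes finitely many values, so by (b) the numbers $\rho_n(q)$, for active $q$, are bounded away from zero. Thus $\sum_ns_n^2<\infty$. This proves the first claim, and it extends~\eqref{eq.bessel} to infinite sums.

Let $Z_k=\sum_{n\in J_k}Y_n$. On the support of $\varphi_{n_0,p}$, only the terms $Y_{n,q}$ with $|q-p|\le10\cdot2^{-n_0}$ are present. Apply~\eqref{eq.bessel} to these terms, multiply by $\rho_{n_0}(p)$ and sum over $p$. By (b),
$$
\EE|DZ_k(q_\infty)|^2\le C\kappa_k^2\sum_{n\in J_k}\ \sum_{q\text{ active}}2^{-nd}\bar\rho(q)\,\xi_n(q)^2\le C\kappa_k^2\sum_{n\in J_k}I_n.
$$
By (W1), the martingale $W_n=\int DZ_k\,\psi_{n,q_n}\,d\Leb$ consists of conditional expectations of $DZ_k(q_\infty)$. For $n\in J_k$ we have
$$
|D(g_n-g_{n_k})(q_n)-W_n|\le C\kappa_k\le\tau_k/2.
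$$
Indeed, by~\eqref{eq.second}, $D(g_n-g_{n_k})$ oscillates by at most $C\kappa_k$ on the support of $\psi_{n,q_n}$. The rest of $Z_k$ is bounded by $C\kappa_k2^{-n}$, so after integration by parts it contributes at most $C\kappa_k$ to $W_n$.

Thus (c) can fail in stage $k$ only if $\sup_n|W_n|>\tau_k/2$. By Doob's inequality, this has probability at most $C\sum_{n\in J_k}I_n$. Summing over $k$ finishes the proof.
\end{proof}

From now on $\gamma$ is fixed.

\subsection{The density along the walk}
We call $p\in\Gamma_{n_0}$ \emph{good} if
$$
0<\mu_{n_0}\big(B(p,14\cdot2^{-n_0})\big)\le Km_{n_0}(p).
$$
These balls overlap at most $29^d$ times, so $q_{n_0}$ is good with probability at least $1-29^d/K\ge\frac45$. If $q_{n_0}$ is good, then (W1) and the definition of $\bar\rho$ give
\begin{equation}\label{eq.rhobar}
\rho_*\le\bar\rho(q_n)\le2^{n_0d}\mu_{n_0}\big(B(q_{n_0},14\cdot2^{-n_0})\big)\le K\rho_*\quad\text{for all }n.
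\end{equation}
In particular, a good starting point is active.

Let $U_n=\mu_\infty(\psi_{n,q_n})$. This is a martingale by (W2).

\begin{lemma}\label{l.survive}
With probability at least $\PP(q_{n_0}\text{ is good})-C\sigma/\vep^2$, we have $U_n\ge(1-\vep)\rho_*$ for all $n\ge n_0$.
\end{lemma}

\begin{proof}
Let $N\le\infty$ be the first time $n$ at which $q_n$ is not active or $|\rho_n(q_n)-\rho_*|>\vep\rho_*$. The probability of a finite path is $\rho_*$ times its probability for the walk with uniform start. On the event $\{q_n=q,\ n<N\}$ we have $\rho_*\le2\rho_n(q)$. So (W3) gives
\begin{equation}\label{eq.occupation}
\PP(q_n=q,\ n<N)\le2\rho_n(q)2^{-nd}=2m_n(q).
\end{equation}

\noindent(1). \emph{The effect of later perturbations.} Put $u_n=2^n\sum_{j\ge n}|z_{j+1}-z_j|$. By~\eqref{eq.v}, $\|u_n\|_2\le C\sum_{j\ge n}2^{n-j}\|a_j\|_2$, so~\eqref{eq.a} gives $\sum_n\|u_n\|_2^2\le C\sigma$. For active $q\in\Gamma_n$, let
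$$
e_n(q)=\xi_n(q)+\frac1{m_n(q)}\int_{z_n^{-1}(B_{n,q})}u_n\,d\mu.
$$
By the Cauchy--Schwarz inequality and (a), we have $\sum_qm_n(q)e_n(q)^2\le2I_n+C\|u_n\|_2^2$. Together with~\eqref{eq.occupation}, this gives
\begin{equation}\label{eq.variation}
\EE\sum_{n<N}e_n(q_n)^2\le C\sigma.
\end{equation}

Let $n<N$, and let $\psi$ be either $\psi_{n,q_n}$ or $\psi_{n+1,q_{n+1}}$. It is supported in $B(q_n,2\cdot2^{-n})$ and has Lipschitz constant at most $C2^{n(d+1)}$. By~\eqref{eq.drift}, for $i=n$ and $i=n+1$,
$$
|\mu_\infty(\psi)-\mu_i(\psi)|\le C2^{nd}\int_{z_n^{-1}(B_{n,q_n})}u_n\,d\mu\le C\rho_*e_n(q_n).
$$
By~\eqref{eq.deviation}, we also have $|\mu_n(\psi_{n+1,q_{n+1}})-\rho_n(q_n)|\le\frac32\rho_*e_n(q_n)$. So there is a constant $C_1\ge1$ such that, for $n<N$, each of
\begin{equation}\label{eq.compare}
|U_n-\rho_n(q_n)|,\qquad|U_{n+1}-\rho_{n+1}(q_{n+1})|,\qquad|U_{n+1}-U_n|
\end{equation}
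is at most $C_1\rho_*e_n(q_n)$.

\smallskip
\noindent(2). \emph{A likely event.} Apply Doob's inequality to the martingale $(U_{n\wedge N}-U_{n_0})/\rho_*$, and Chebyshev's inequality to~\eqref{eq.variation}. Together with Lemma~\ref{l.load}, they show that outside an event of probability $C\sigma/\vep^2$ the following hold:
\begin{itemize}
\item $|U_n-U_{n_0}|\le\vep\rho_*/4$ for all finite $n\le N$;
\item $C_1e_n(q_n)\le\vep/4$ for all $n<N$;
\item every $q_n$ satisfies (c).
\end{itemize}
Assume this, and assume that $q_{n_0}$ is good, so that $N>n_0$. By~\eqref{eq.compare}, for all finite $n\le N$,
\begin{equation}\label{eq.band}
|U_n-\rho_*|\le\vep\rho_*/2,\qquad|\rho_n(q_n)-\rho_*|\le3\vep\rho_*/4.
\end{equation}

\noindent(3). \emph{On this event $N=\infty$.} Suppose that $N=n+1$ is finite. In view of~\eqref{eq.band}, we reach a contradiction if we show that $q_{n+1}$ is active. It satisfies (c) by assumption, and it satisfies (b) by~\eqref{eq.rhobar} and~\eqref{eq.band}.

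To check (a), note that by Lemma~\ref{l.uniform},
$$
\mu_{n+1}(B_{n+1,q_{n+1}})\le\mu_n\big(B(q_{n+1},10\cdot2^{-n-1})\big)\le\sum_p\mu_n(\varphi_{n+1,p}),
$$
where $p$ runs over the $23^d$ points of $\Gamma_{n+1}$ within $11\cdot2^{-n-1}$ of $q_{n+1}$. Each of them has the form $q_n+2^{-n-1}j$ with $|j|\le13$. Since $\xi_n(q_n)\le\frac12$, and $\rho_n(q_n)\le3\rho_{n+1}(q_{n+1})$ by~\eqref{eq.band},
$$
\mu_n(\varphi_{n+1,p})\le\tfrac32\,2^{-(n+1)d}\rho_n(q_n)\le\tfrac92\,m_{n+1}(q_{n+1}).
$$
As $\frac92\cdot23^d\le K$, condition (a) holds. Hence $N=\infty$, and the lemma follows from~\eqref{eq.band}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.ac}]
Choose $\sigma$ so that the term $C\sigma/\vep^2$ in Lemma~\ref{l.survive} is at most $\vep$. Let $\varrho$ be the density of the absolutely continuous part of $\mu_\infty$. The probability density $\psi_{n,q_n}$ is bounded by $2^{nd}$ and supported in $B(q_\infty,4\cdot2^{-n})$, and the law of $q_\infty$ is absolutely continuous. By the Lebesgue differentiation theorem, $U_n\to\varrho(q_\infty)$ almost surely. Therefore
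$$
\PP\big(\varrho(q_\infty)\ge(1-\vep)\rho_*\big)\ge\PP(q_{n_0}\text{ is good})-\vep>0,
$$
and the absolutely continuous part of $\mu_\infty$ is not zero. It is invariant because $g_\infty$ is bi-Lipschitz. By ergodicity, $\mu_\infty=\varrho\cdot\Leb$.

Suppose now that $|\rho_{n_0}-1|\le\vep$. Then every $p\in\Gamma_{n_0}$ is good, because
$$
\mu_{n_0}\big(B(p,14\cdot2^{-n_0})\big)\le31^d(1+\vep)2^{-n_0d}\le Km_{n_0}(p).
$$
The density of $q_\infty$ is at most $1+\vep$. So $\varrho\ge(1-\vep)^2\ge1-2\vep$ on a set of volume at least $(1-\vep)/(1+\vep)\ge1-2\vep$. It follows that
$$
\int|\varrho-1|\,d\Leb=2\int(1-\varrho)_+\,d\Leb\le8\vep.\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{main.converse}}\label{s.proofA}

A schedule with a single stage already gives a bi-Lipschitz map with an absolutely continuous measure. To get a $C^1$ map we need infinitely many stages, and each must start with very small energy. The entropy formula for the Lipschitz limit tells us that it is enough to wait.

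Let $\sigma$ be given by Proposition~\ref{p.ac}. We say that a schedule is \emph{admissible} if
$$
\cE_{n_k}\le2^{-k-2}\sigma\kappa_k
$$
for each of its terms $n_k$. By~\eqref{eq.sumI}, an admissible schedule satisfies $\sum_nI_n\le\sigma$.

\begin{lemma}\label{l.extend}
For a finite admissible schedule, $\cE_n\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By~\eqref{eq.a} we have $\|a_n\|_2\to0$, and hence $\|b_n\|_2\to0$. By Proposition~\ref{p.ac}, $\mu_\infty$ is absolutely continuous. So Lemma~\ref{l.load} implies that $Dg_n\circ z_\infty\to Dg_\infty\circ z_\infty$ in $\mu$-measure. Moreover, by Lemma~\ref{l.rough}(i) and~\eqref{eq.drift},
$$
|A_n-Dg_n\circ z_\infty|\le Cb_n.
$$
Since the cocycles $A_n$ are bounded, they converge in $L^2(\mu)$ to $A=Dg_\infty\circ z_\infty$. After a change on a null set, $A\in\cA$. Lemma~\ref{l.taylor} gives $\cL(A_n)\to\cL(A)$, and Lemma~\ref{l.pesin} gives $\cL(A)\le2h_\mu(f)$. By~\eqref{eq.ruelle}, $\Delta(g_n)\to0$.
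\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
Take $c(\vep)=\sigma\gamma/4$. Then~\eqref{eq.start} says that the schedule $(n_0)$ is admissible. Adding a term $n_{k+1}$ to a finite schedule $(n_0,\dots,n_k)$ does not change $g_n$ or $\cE_n$ for $n\le n_{k+1}$. So by Lemma~\ref{l.extend}, every finite admissible schedule has an admissible extension by one term. In this way we obtain an infinite admissible schedule.

For this schedule, Lemma~\ref{l.uniform} gives $\sup|Dg_n-Dg_{n_k}|\le4\tau_k$ for all $n\ge n_k$. Hence $g_n$ converges in the $C^1$ topology. The limit $g=g_\infty$ satisfies $d_{C^1}(f_0,g)\le4\delta$, so it belongs to $\cU$. By Lemma~\ref{l.shadow} we have $z_g=z_\infty$, and the assertions on $\mu_g=\mu_\infty$ follow from Proposition~\ref{p.ac}.

Finally, an active point $q\in\Gamma_n$ has $m_n(q)>0$, so it is within $2\cdot2^{-n}$ of $z_n(\Lambda)$. By~\eqref{eq.drift}, every $Y_n$ is supported in the $11\cdot2^{-n_0}$-neighborhood of $z_{f_0}(\Lambda)$.
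\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.converse}]
Let $c=c(\frac12)$, $\delta_*=c\delta_0$ and $C_*=5/c$. Suppose that $\Delta(f,\mu)<\delta\le\delta_*$. Since $\Delta$ is continuous, there is a smooth $f_0$ with $d_{C^1}(f,f_0)\le\delta/c$ and $\Delta(f_0)<\delta$. For large $n_0$, Proposition~\ref{p.main} applies with $\delta/c$ in place of $\delta$, and it gives the required $g$.

If $\Delta(f,\mu)=0$, then $\delta$ can be taken arbitrarily small. Conversely, if $g\in\cU$ and $\mu_g$ is absolutely continuous, then $\Delta(g)=0$ by Lemma~\ref{l.pesin}. If such maps accumulate on $f$, then $\Delta(f,\mu)=0$ by continuity.
\end{proof}

\section{Realization of ergodic systems}\label{s.realization}

In this section $(X,m,T)$ is an ergodic system with entropy $h\in(0,\infty)$; in particular it is aperiodic. It remains to place this system on a hyperbolic set with small defect.

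\subsection{Symbolic models}
We use Krieger's embedding theorem~\cite{Kri}, in the form of~\cite[Theorem 28.1]{DGS}: a mixing subshift of finite type with topological entropy larger than $h$ carries an invariant measure isomorphic to $(X,m,T)$. The following refinement is standard.

\begin{lemma}\label{l.krieger}
Let $\Sigma$ be a mixing subshift of finite type and $w_0$ a word of $\Sigma$. Let $\nu$ be an ergodic measure on $\Sigma$ with entropy larger than $h$. Then every weak* neighborhood $\cV$ of $\nu$ contains an invariant measure which is isomorphic to $(X,m,T)$ and is supported on sequences where $w_0$ occurs with bounded gaps.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is a one-step shift, and that $\cV$ prescribes the frequencies of finitely many words up to some tolerance. Take $h'$ strictly between $h$ and the entropy of $\nu$. For large $\ell$, there are at least $e^{\ell h'}$ words of length $\ell$ which have these frequencies up to half the tolerance. By mixing, there is $s$ independent of $\ell$ such that each of them sits, at a fixed position, in a word of length $\ell+s$ and in a word of length $\ell+s+1$, both of which begin with $w_0$ and can be followed by $w_0$.

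The concatenations of these longer words form a subshift $\Sigma_1\subset\Sigma$. It is mixing because the two lengths are coprime. Its entropy is at least $\ell h'/(\ell+s)$, which exceeds $h$ for large $\ell$. Let $\Sigma_2\supset\Sigma_1$ consist of the sequences all of whose subwords of length $\ell^2$ occur in $\Sigma_1$. This is a mixing subshift of finite type. For large $\ell$, all its invariant measures lie in $\cV$, and $w_0$ occurs with bounded gaps in all its sequences. Apply Krieger's theorem to $\Sigma_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main.local}}
We use the theory of Markov partitions and equilibrium states from~\cite{Bow}. The map $f$ is topologically mixing. Write $\phi=\log\big|\det Df|_{E^u}\big|$, let $\nu_t$ be the unique equilibrium state of $-t\phi$, and put $h_t=h_{\nu_t}(f)$ and $\lambda_t=\int\phi\,d\nu_t$. Then $\nu_1=\Leb$, and $\nu_t\to\Leb$ as $t\to1$. Since $h_{\Leb}(f)<h_{top}(f)$, the function $\phi$ is not cohomologous to a constant, so $\nu_t\ne\nu_1$ for $t\ne1$. For $0<t<1$, adding the inequalities
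$$
h_t-t\lambda_t>h_1-t\lambda_1,\qquad t(h_1-\lambda_1)\ge t(h_t-\lambda_t)
$$
gives $h_t>h_1=h$.

Let $\pi:\Sigma\to\TT^d$ be the coding by a Markov partition. The boundary of the partition is closed and nowhere dense, and it is the union of a forward invariant set and a backward invariant set. Take a word $w_0$ such that the image of a cylinder defined by $w_0$ misses this boundary. If $w_0$ occurs in a sequence with bounded gaps, then the corresponding orbit never meets the boundary. So $\pi$ is injective on such sequences.

Apply Lemma~\ref{l.krieger} to the lifts of $\nu_t$ with $t\uparrow1$, and project by $\pi$. We obtain $f$-invariant measures $\mu^{(i)}\to\Leb$, each isomorphic to $(X,m,T)$. Since they all have entropy $h_{\Leb}(f)$,
$$
\Delta(f,\mu^{(i)})\to\Delta(f,\Leb)=0.
$$
Now fix small $\vep$ and $\delta$, take $f_0=f$, and choose $n_0$ so that the second term in~\eqref{eq.start} is less than $c(\vep)\delta$. For large $i$, the measure $\mu=\mu^{(i)}$ satisfies all the hypotheses of Proposition~\ref{p.main}, including the last one. We get a $C^1$ Anosov diffeomorphism $g$ with $d_{C^1}(f,g)\le4\delta$ and $\mu_g=\varrho\cdot\Leb$, where $\int|\varrho-1|\,d\Leb\le8\vep$. The conjugacy $z_g$ is an isomorphism from $(f,\mu)$ to $(g,\mu_g)$. As $\vep$ and $\delta$ are arbitrary, the proof is complete.\qed

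\subsection{Proof of Theorem~\ref{main.realization}}
\noindent(i). We use the following result of Bochi, Katok and Rodriguez Hertz~\cite{BKR}. Consider a hyperbolic automorphism of $\TT^d$ with simple Lyapunov exponents $\lambda_1>\dots>\lambda_d$. Any strictly decreasing list with the same signs, zero sum, and strictly smaller proper partial sums is the list of Lyapunov exponents of a smooth volume preserving diffeomorphism, joined to the automorphism by a path of Anosov diffeomorphisms.

Such automorphisms exist for every $d\ge2$. Taking a power, we get one with topological entropy $h_0>h$. Apply the result to the list $(h\lambda_i/h_0)$. The diffeomorphism $f$ thus obtained has $h_{top}(f)=h_0$ by structural stability, and $h_{\Leb}(f)=h$ by the Pesin formula. Theorem~\ref{main.local} gives the conclusion.

\smallskip
\noindent(ii). We start from a weighted version of Bowen's horseshoe~\cite{Bow2}. Let $p=(p_1,\dots,p_k)$, $k\ge2$, be a probability vector with positive entries, and let $\ell_n=\frac12(1+\frac1{n+1})$. For each word $w=i_1\dots i_n$, take a closed interval $Q_w\subset[0,1]$ of length $p_{i_1}\cdots p_{i_n}\ell_n$, so that $Q_{w1},\dots,Q_{wk}$ lie in $Q_w$ in this order, separated by equal gaps, and reach its endpoints. The resulting Cantor set has measure $p_{i_1}\cdots p_{i_n}/2$ in $Q_w$.

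Define increasing homeomorphisms $F^p_i:[0,1]\to Q_i$ with $F^p_i(Q_w)=Q_{iw}$. They multiply the lengths of the gaps of generation $n$ by $p_i\frac{n+1}{n+3}$. So on each gap we may choose $F^p_i$ to be a diffeomorphism with derivative $p_i$ at the endpoints, such that the derivative tends uniformly to $p_i$ as $n\to\infty$. Then $F^p_i$ is $C^1$, with derivative $p_i$ on the Cantor set.

Choose a non-uniform positive probability vector $\hat p$ with entropy $h/(d-1)$, and let $p$ be the product of $d-1$ copies of $\hat p$. For each symbol $i=(i_2,\dots,i_d)$, define $f$ on the box $Q_i\times[0,1]^{d-1}$ by
$$
f\big(F^p_i(x_1),x_2,\dots,x_d\big)=\big(x_1,F^{\hat p}_{i_2}(x_2),\dots,F^{\hat p}_{i_d}(x_d)\big).
$$
These are orientation preserving embeddings of disjoint boxes, with disjoint images. Since $d\ge2$, they extend to a $C^1$ diffeomorphism $f$ which is the identity outside a compact subset of an open ball. After rescaling, we regard this ball as a subset of $\TT^d$.

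The maximal invariant set $\Lambda$ in the boxes is hyperbolic and conjugate to a full shift. At points of $\Lambda$ with current symbol $i$, the unstable and stable Jacobians are $1/p_i$ and $p_i$. Thus
$$
\Delta(f,\mu)=2\Big(-\sum_i\mu[i]\log p_i-h_\mu(f)\Big).
$$
The Bernoulli measure given by $p$ has entropy $h$. Since $p$ is not uniform, it is a limit of Bernoulli measures with larger entropy. By Lemma~\ref{l.krieger}, the set $\Lambda$ carries measures isomorphic to $(X,m,T)$ with arbitrarily small defect.

Apply Proposition~\ref{p.main} to such a measure, with $n_0$ large and with a smooth $f_0$ near $f$ which is the identity outside a compact subset of the ball. The resulting $g$ is also the identity outside a compact subset of the ball, so it can be transferred to a chart of any closed manifold of dimension $d$. The measure $\mu_g$ is absolutely continuous, and $(g,\mu_g)$ is isomorphic to $(X,m,T)$.\qed

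\end{document}
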